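\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[paper=letterpaper,margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}{Definition}[section]

\newcommand{\eps}{\varepsilon}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\vp}{\mathbf{p}}
\newcommand{\vy}{\mathbf{y}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\Bx}{\mathrm{box}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\Max}{\textup{\textsc{Max}}}

\begin{document}

\title{Optimal Ratios for Explicit Submodular Maximization\\ via a New Bound for Transversal Matroids}
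\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Submodular maximization subject to a matroid constraint is usually solved by rounding a fractional solution, and the limits of this method are usually proved in the value oracle model. However, many of the motivating objectives, such as cut and coverage functions, are explicit sums of small terms. Oracle lower bounds do not apply to them, and under a cardinality constraint semidefinite programming is known to do much better than the general method. We determine what happens under a general matroid constraint, assuming the Unique Games Conjecture. For every finite family of non-negative submodular terms, we identify the best ratio within which the optimal value can be approximated in polynomial time. For monotone terms this ratio is the correlation gap, so pipage rounding of a linear program is optimal. For example, the ratio for Max Vertex Coverage is exactly $3/4$. For Max-Cut and Max-DiCut it is exactly $1/2$, whereas the previous hardness for Max-Cut was above $0.85$. For directed hypergraph cuts it is strictly below $1/2$. The hardness results rest on a new transversal matroid on a discrete cube. Every dictator set is a base of this matroid, yet no independent set with small influences is noticeably denser than a base on any noise-stable region.
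\end{abstract}

\section{Introduction} \label{sec:introduction}

Maximizing a non-negative submodular function $f\colon 2^\cN \to \bR_{\geq 0}$ over the independent sets of a matroid is a central problem of combinatorial optimization.\footnote{Formal definitions appear in Section~\ref{sec:preliminaries}.} Its special cases include constrained versions of Max-Cut, Max-DiCut and Max-Coverage. The most successful approach to it has two steps. One first finds a point of the matroid polytope at which the multilinear extension of $f$ is large, and then rounds this point without loss. Ageev and Sviridenko~\cite{AS04} introduced the approach for cut and coverage functions. C\u{a}linescu et al.~\cite{CCPV11} extended it to all monotone submodular functions and obtained the optimal ratio $1 - 1/e$.

For non-monotone functions progress has been gradual. Feldman et al.~\cite{FNS11} obtained $1/e$, Buchbinder and Feldman~\cite{BF24} reached $0.401$, and Aggarwal and Du~\cite{AD26} recently solved the fractional problem within $2\sqrt{3} - 3 \approx 0.464$. On the negative side, the bound $0.478$ of Oveis Gharan and Vondr\'ak~\cite{OV11} was improved to $8/17 \approx 0.471$ by Feldman and Kuhnle~\cite{FK26} (see also~\cite{AL26}). Thus, for a function given by a value oracle, little room is left for improvement.

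These negative results count oracle queries. Dobzinski and Vondr\'ak~\cite{DV12} showed how to turn such results into computational hardness, but only for functions described by circuits that hide their structure. The objectives that motivate the problem are different. A cut function is an explicit sum of terms, each depending on two elements, and an algorithm can read all the terms. This makes a large difference. Without constraints, the oracle threshold is $1/2$~\cite{BFNS15,FMV11}, while semidefinite programming gives $0.878$ for Max-Cut~\cite{GW95}. Under a cardinality constraint, pipage rounding gives $1/2$ for Max-Cut and $3/4$ for Max Vertex Coverage~\cite{AS04}, while semidefinite programming gives about $0.858$ and $0.929$~\cite{AS19,Man19,RT12}. Makarychev et al.~\cite{MPV25} extended the ratio $0.858$ to any constant number of cardinality constraints, but for a general matroid they obtained only $1/2$.

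It is therefore natural to ask whether the two step approach is the right one for explicit objectives, or whether it only appears optimal because the oracle hides information. For coverage with unbounded frequencies, Feige's theorem~\cite{Fei98} shows that it is the right one. For terms of bounded size the question was open. To the best of our knowledge, the strongest hardness results for Max-Cut and Max Vertex Coverage under a matroid constraint were those inherited from the unconstrained and cardinality constrained problems~\cite{AS19,KKMO07}, and all of them are above $0.85$.

\subsection{Our Contribution}

We answer this question for every family of terms, assuming the Unique Games Conjecture (UGC). Let $\Gamma$ be a finite family of non-negative submodular functions. We write $\Max(\Gamma)$ for the problem of maximizing a non-negative combination of terms from $\Gamma$ subject to a matroid constraint. Section~\ref{sec:preliminaries} defines a constant $\alpha(\Gamma)$ that depends only on $\Gamma$ and does not refer to matroids. Our main theorem shows that this constant is the threshold of the problem.

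\begin{theorem} \label{thm:main}
For every $\Gamma$ and $\eps > 0$, the optimal value of $\Max(\Gamma)$ can be approximated within $\alpha(\Gamma) - \eps$ in polynomial time. Assuming the UGC, it is NP-hard to approximate it within $\alpha(\Gamma) + \eps$, even when the matroid is an explicitly given transversal matroid.
\end{theorem}

For the classical objectives we compute the threshold. In these cases a matching solution can be found by linear programming and pipage rounding, so semidefinite programming gives no improvement at all. The \emph{correlation gap} $\kappa(\Gamma)$~\cite{ADSY12} is the infimum, over $f \in \Gamma$ and distributions $\mu$ with $\bE_\mu[f] > 0$, of $\bE_{\mu'}[f] / \bE_\mu[f]$, where $\mu'$ is the product distribution with the marginals of $\mu$.

\begin{theorem} \label{thm:monotone}
If all the functions in $\Gamma$ are monotone, then $\alpha(\Gamma) = \kappa(\Gamma)$, and a $\kappa(\Gamma)$-approximate solution can be found in polynomial time. In particular, the threshold for Max-Coverage in which every point lies in $k$ sets is $1 - (1 - 1/k)^k$, which is $3/4$ for Max Vertex Coverage.
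\end{theorem}

\begin{theorem} \label{thm:cut}
Max-Cut and Max-DiCut subject to a matroid constraint admit a polynomial time $1/2$-approximation. Assuming the UGC, for every $\eps > 0$ it is NP-hard to tell whether some independent set cuts a $1 - \eps$ fraction of the weight of a graph, or none cuts more than a $1/2 + \eps$ fraction. This holds even for bipartite graphs.
\end{theorem}

The algorithms in these two theorems are simple variants of those in~\cite{AHS01,AS04,CCPV11}, and our contribution is their optimality. We next show that the barrier of $1/2$ can be crossed with explicit terms, as Oveis Gharan and Vondr\'ak~\cite{OV11} showed for oracles. A directed hyperedge is \emph{cut} by a set if the set contains one of its tails and misses one of its heads.

\begin{theorem} \label{thm:hyper}
Assuming the UGC, maximizing a directed hypergraph cut subject to a matroid constraint is NP-hard to approximate within $66/133 + \eps$ for every $\eps > 0$, even for hyperedges of size at most $4$. Note that $66/133 < 0.497$.
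\end{theorem}

Two further results complete the picture. The first uses our matroid inside the objective. It improves over the hardness factors of Austrin~\cite{Aus10}, which are $0.695$ for general terms and $0.739$ for symmetric terms. The second shows that, for explicit objectives, transversal matroids are strictly harder than partition matroids (assuming the UGC and $\mathrm{P} \neq \mathrm{NP}$, with the usual caveat for randomized algorithms).

\begin{theorem} \label{thm:unconstrained}
Assuming the UGC, for every $\eps > 0$ there is a finite family of non-negative symmetric submodular functions for which \emph{unconstrained} maximization is NP-hard to approximate within $2/3 + \eps$.
\end{theorem}

\begin{theorem} \label{thm:partition}
There is a constant $c > 0$ such that Max-Cut over the independent sets of a partition matroid admits a randomized polynomial time $(1/2 + c)$-approximation.
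\end{theorem}

\paragraph{Remark.} Our results do not narrow the remaining gap in the value oracle model. Note also that, for a general non-monotone family, the algorithm of Theorem~\ref{thm:main} approximates the optimal value, and we do not show how to find a solution attaining this approximation.

\subsection{Techniques and Paper Structure}

Our reduction follows the framework of Khot et al.~\cite{KKMO07} and Raghavendra~\cite{Rag08}. The elements are points of discrete cubes, and the intended solutions are \emph{dictators}, i.e., sets defined by one coordinate. The obstacle in this framework is the existence of good solutions in which no coordinate is influential, such as halfspaces. These solutions correspond to Gaussian rounding, and they are the reason that Max-Cut is easier than $1/2$. A cardinality constraint does not exclude them, because a halfspace can have the same density as a dictator.

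We exclude them with a matroid. Place ``slots'' evenly on a $p$ fraction of the cube, and call a set independent if its points can be moved to distinct slots by changing at most one coordinate of each point. A dictator of density $p$ is independent, since moving along its own coordinate spreads it evenly. In contrast, most points of a halfspace with small influences are far from its boundary, so only about a $p$ fraction of them can be kept. Section~\ref{sec:bounds} turns this intuition into a general bound: if an independent set has small influences, then after smoothing its density is at most roughly $p$ almost \emph{everywhere}. Such a solution is no better than a point of the box $[\mathbf{0}, \vp]$. Conversely, an algorithm can always use every point of this box, since the matroid polytope is down-closed and pipage rounding is lossless. This is why the two sides match.

Linear programs were shown to be optimal under the UGC for other problems, such as strict constraint satisfaction~\cite{KMTV11} and multiway partitioning~\cite{EVW13}. There, the reason is a hard constraint or a minimization objective, and no matroid is involved. The example behind Theorem~\ref{thm:hyper} is modeled on the symmetry gap examples of~\cite{FK26,OV11}, combined with the use of pairwise independence from~\cite{Aus10,AM09}.

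Section~\ref{sec:ratios} derives Theorems~\ref{thm:main}--\ref{thm:hyper} from one general reduction. Section~\ref{sec:bounds} proves the new bound, and Section~\ref{sec:reduction} describes and analyzes the reduction. Theorems~\ref{thm:unconstrained} and~\ref{thm:partition} are proved in the appendices.

\section{Preliminaries} \label{sec:preliminaries}

\paragraph{The objective function:}
We identify sets with their characteristic vectors. A function $f$ is \emph{submodular} if $f(A) + f(B) \geq f(A \cup B) + f(A \cap B)$ for all $A, B$. It is \emph{monotone} if $f(A) \leq f(B)$ whenever $A \subseteq B$, and \emph{symmetric} if every set has the same value as its complement. Throughout, $\Gamma$ is a finite family of non-negative submodular functions with rational values, not all identically zero, each depending on at most $k$ bits. A \emph{$\Gamma$-objective} over $\cN$ is a function
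\[
  f(x) = \sum_{e} w_e \cdot f_e(x|_e) \enspace,
\]
where every \emph{term} $e$ consists of a tuple of distinct elements of $\cN$, a function $f_e \in \Gamma$ and a rational weight $w_e \geq 0$. We write $i \in e$ if $i$ appears in the tuple. The \emph{multilinear extension} $F(\vy)$ is the expected value of $f$ on a random set containing each element $i$ independently with probability $y_i$. It equals $\sum_e w_e F_e(\vy|_e)$, where $F_e$ is the multilinear extension of $f_e$, and so it can be computed exactly.

\paragraph{Problem definition:}
An instance of $\Max(\Gamma)$ is a $\Gamma$-objective and a matroid $\cM$ over the same ground set. We denote by $\OPT$ the largest value of an independent set, and by $P(\cM)$ the convex hull of the independent sets. Our algorithms access $\cM$ through an independence oracle. A matroid is \emph{transversal} if its elements form one side of a bipartite graph, and a set is independent exactly when it can be matched into the other side.

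\begin{definition}
A \emph{local solution} for a $\Gamma$-objective consists of a vector $\vp \in [0, 1]^\cN$, a symmetric matrix $X$ with diagonal $\vp$ such that $X - \vp\vp^\top$ is positive semidefinite, and a distribution $\mu_e$ over $\{0, 1\}^e$ for every term $e$ such that $\bE_{\mu_e}[x_i x_j] = X_{ij}$ for all $i, j \in e$. We let
\[
  \val = \sum_e w_e \cdot \bE_{\mu_e}[f_e]
  \qquad\text{and}\qquad
  \Bx(\vp) = \max_{\mathbf{0} \leq \vy \leq \vp} F(\vy) \enspace.
\]
The constant $\alpha(\Gamma)$ is the infimum of $\Bx(\vp) / \val$ over all $\Gamma$-objectives and all their local solutions with $\val > 0$.
\end{definition}

\paragraph{Functions on cubes:}
Expectations and norms of functions $g\colon \bZ_q^K \to \bR$ are taken under the uniform measure. Let $\bE_c\, g$ be the result of averaging $g$ over coordinate $c$. The \emph{influence} $\Inf_c(g) = \|g - \bE_c\, g\|_2^2$ is a convex function of $g$. For $\rho \in (0, 1)$, $T_\rho g(\omega)$ is the expected value of $g$ after every coordinate of $\omega$ is independently resampled with probability $1 - \rho$. The operator $T_\rho$ is self-adjoint, commutes with translations and with permutations of the coordinates, and multiplies the degree $j$ part of a function by $\rho^j$ (see~\cite{OD14}). Let $g^{\leq d}$ be the part of $g$ of degree at most $d$. Since $j\rho^{2j} \leq 1/(1 - \rho)$ for all $j$, every $Z\colon \bZ_q^K \to [0, 1]$ obeys
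\begin{equation} \label{eq:noise}
  \sum_{c = 1}^K \Inf_c(T_\rho Z) \leq \frac{1}{1 - \rho}
  \qquad\text{and}\qquad
  \|T_\rho Z - (T_\rho Z)^{\leq d}\|_2 \leq \rho^d \enspace.
\end{equation}

\subsection{Previous Results}

\begin{theorem}[Pipage rounding~\cite{CCPV11,Von13}] \label{thm:pipage}
Given $\vy \in P(\cM)$ and exact access to the multilinear extension $F$ of a submodular function $f$, one can find in polynomial time an independent set $S$ with $f(S) \geq F(\vy)$.
\end{theorem}

\begin{theorem}[Hypercontractivity~\cite{OD14,Wol07}] \label{thm:hypercontractivity}
For every $q$ and $\rho \in (0, 1)$ there is $r > 2$ such that $\|T_\rho g\|_r \leq \|g\|_2$ for all $K$ and all $g\colon \bZ_q^K \to \bR$.
\end{theorem}

The next theorem requires some notation. Let $\nu$ be a distribution over $\bZ_q^k$ with uniform marginals, and let $\omega^1, \dotsc, \omega^k \in \bZ_q^K$ be such that the tuples $(\omega^1_c, \dotsc, \omega^k_c)$, $c \in [K]$, are independent samples from $\nu$. For every $i \in [k]$, fix an orthonormal basis $\xi_{i, 1}, \dotsc, \xi_{i, q - 1}$ of the mean zero functions on $\bZ_q$. Let $\zeta_1, \dotsc, \zeta_K$ be independent centered Gaussian vectors, each with the same covariance as the vector $(\xi_{i, l}(\omega^i_1))_{i, l}$. A function $g_i(\omega^i)$ is a polynomial in the values $\xi_{i, l}(\omega^i_c)$, with at most one factor per coordinate $c$ in every monomial. We denote by $g_i[\zeta]$ the result of replacing each such value with $(\zeta_c)_{i, l}$.

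\begin{theorem}[Invariance principle~\cite{IM12,MOO10}] \label{thm:invariance}
For every $\nu$, Lipschitz function $\Psi\colon \bR^k \to \bR$, integer $d$ and $\eps > 0$, there is $\tau > 0$ for which the following holds for all $K$. If $g_1, \dotsc, g_k$ have degree at most $d$, variance at most $1$ and all influences at most $\tau$, then
\[
  \big|\bE[\Psi(g_1(\omega^1), \dotsc, g_k(\omega^k))] - \bE[\Psi(g_1[\zeta], \dotsc, g_k[\zeta])]\big| \leq \eps \enspace.
\]
\end{theorem}

\paragraph{Unique Games.}
An instance is a bipartite graph with sides $U$ and $W$, and a permutation $\pi_{uv}$ of $[K]$ for every edge with $u \in U$ and $v \in W$. A labeling $\ell\colon U \cup W \to [K]$ satisfies this edge if $\ell(u) = \pi_{uv}(\ell(v))$. The UGC~\cite{Kho02} states that for every $\eta > 0$ there is $K$ for which it is NP-hard to distinguish between \emph{yes instances}, in which some labeling satisfies a $1 - \eta$ fraction of the edges, and \emph{no instances}, in which no labeling satisfies more than an $\eta$ fraction. A random labeling satisfies a $1/K$ fraction, so $K \geq 1/\eta$ in a no instance.

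\section{The Optimal Ratios} \label{sec:ratios}

All the hardness results of this section follow from the next theorem, which is proved in Section~\ref{sec:reduction}.

\begin{theorem} \label{thm:reduction}
Fix a $\Gamma$-objective over a ground set $V$, a local solution for it, and $\eps > 0$. Assuming the UGC, it is NP-hard to distinguish instances of $\Max(\Gamma)$ with $\OPT \geq \val - \eps$ from instances with $\OPT \leq \Bx(\vp) + \eps$. The matroids of these instances are transversal. Their elements are divided into classes indexed by $V$, and each of their terms applies some $f_e$ to one element from the class of every $i \in e$. The total weight is the same as in the fixed objective.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:main}}

For the hardness, apply Theorem~\ref{thm:reduction}, with a small enough error parameter, to a local solution with $\Bx(\vp)/\val \leq \alpha(\Gamma) + \eps/2$.

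For the algorithm, maximize $\val$ over the local solutions with $\vp \in P(\cM)$. This is a convex program, because $X - \vp\vp^\top \succeq 0$ is equivalent to $\left(\begin{smallmatrix} 1 & \vp^\top \\ \vp & X \end{smallmatrix}\right) \succeq 0$. Every independent set gives a feasible solution, so the value of the program is at least $\OPT$. Fix the loops of $\cM$ to $0$ and delete their rows and columns. Then the product distribution with marginals $1/(2|\cN|)$ is an interior point of the feasible region within its affine hull, and $P(\cM)$ has an efficient separation oracle. Hence, the ellipsoid method finds a feasible solution up to an exponentially small additive loss. Since $\OPT$ is either $0$ or at least inverse exponential in the input size, we get a feasible solution with $\val \geq (1 - \eps) \cdot \OPT$.

The polytope $P(\cM)$ is down-closed, and thus contains the box $[\mathbf{0}, \vp]$. By Theorem~\ref{thm:pipage},
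\[
  \alpha(\Gamma) \cdot \val \leq \Bx(\vp) \leq \OPT \leq \frac{\val}{1 - \eps} \enspace,
\]
and so $\val$ determines $\OPT$ up to a factor of $(1 - \eps) \cdot \alpha(\Gamma) \geq \alpha(\Gamma) - \eps$. \qed

\subsection{Monotone Terms and Cuts}

Here we use the \emph{linear relaxation}, obtained from the above program by dropping $X$ and requiring only that every $\mu_e$ has marginals $\vp|_e$. It can be solved exactly. Note also that for an objective with a single term, every distribution $\mu$ defines a local solution with $X = \bE_\mu[xx^\top]$.

\begin{proof}[Proof of Theorem~\ref{thm:monotone}]
By the definition of $\kappa(\Gamma)$, every local solution and every solution of the linear relaxation obeys $F(\vp) \geq \kappa(\Gamma) \cdot \val$. Hence, $\alpha(\Gamma) \geq \kappa(\Gamma)$, and applying Theorem~\ref{thm:pipage} to an optimal solution of the linear relaxation gives a $\kappa(\Gamma)$-approximation. Monotonicity gives $\Bx(\vp) = F(\vp)$, so objectives with a single term show that $\alpha(\Gamma) \leq \kappa(\Gamma)$.

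For coverage, $\Gamma$ contains only the OR of $k$ bits. The standard inequality $1 - \prod_i (1 - p_i) \geq (1 - (1 - 1/k)^k) \cdot \min\{1, \sum_i p_i\}$ (see~\cite{AS04}) lower bounds its correlation gap, and the uniform distribution over singletons attains this bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cut}]
An undirected edge is the sum of two opposite arcs, so it suffices to give the algorithm for Max-DiCut and the hardness for Max-Cut. Solve the linear relaxation, and let $y_i = \min\{p_i, 1/2\}$. An arc $(i, j)$ contributes at most $\min\{p_i, 1 - p_j\}$ times its weight to the relaxation, and $y_i(1 - y_j)$ times its weight to $F(\vy)$. If $p_i \leq 1/2$, then $y_i(1 - y_j) \geq p_i/2$, and otherwise $y_i(1 - y_j) \geq (1 - p_j)/2$. Thus, $F(\vy) \geq \OPT/2$, and we can round $\vy$ by Theorem~\ref{thm:pipage}.

For the hardness, take a single edge, and let $\mu$ be uniform over $\{01, 10\}$. Then $\val = 1$ and $\vp = (1/2, 1/2)$. For every $\vy \leq \vp$,
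\[
  F(\vy) = y_1 + y_2 - 2y_1y_2 = \tfrac{1}{2} - 2(\tfrac{1}{2} - y_1)(\tfrac{1}{2} - y_2) \leq \tfrac{1}{2} \enspace.
\]
Theorem~\ref{thm:reduction} now applies, and its two classes form a bipartition of the graph.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hyper}}

Let $n$ be large. The ground set consists of $n$ pairs $\{a_j, b_j\}$ and two more elements $t$ and $z$. We use the name of an element also for its bit. The objective is
\[
  \frac{6}{n} \sum_{j = 1}^n [a_j(1 - b_j) + b_j(1 - a_j)] \;+\; 63n \cdot z(1 - t) \;+\; 64 \cdot \mathop{\mathrm{avg}}_{x, x', x''} t(1 - xx'x'') \enspace,
\]
where the average is over triples of elements taken from three different pairs. Every term is the cut function of a directed hyperedge of size at most $4$, and is submodular.

Give the elements of the pairs marginal $1/2$, and let $p_z = 1/n$ and $p_t = 1 - 1/n$. In the distributions of the first two kinds of terms, let $b_j = 1 - a_j$ and $z = 1 - t$. In the distribution of a term of the third kind, let $(x, x', x'')$ be uniform over $\{000, 011, 101, 110\}$ and independent of $t$. These four bits are pairwise independent. Hence, all the distributions agree with one block diagonal covariance matrix, whose blocks are the covariance matrices of $(a_j, b_j)$ and of $(z, t)$. This matrix is positive semidefinite, so we get a local solution, and $\val = 6 + 63 + 64(1 - 1/n)$.

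Consider $\vy \leq \vp$, and let $s$ be its average over the elements of the pairs. The first part of $F(\vy)$ is at most $12s$, and also at most $3$ by the calculation in the proof of Theorem~\ref{thm:cut}. The second part is at most $63(1 - y_t)$. Three independent uniform elements of the pairs come from different pairs with probability at least $1 - 3/n$, so the third part is at most $64y_t(1 - s^3 + 3/n)$. The sum of these bounds is affine in $y_t$. At $y_t = 0$ it is at most $66$. At $y_t = 1$ it is at most $64 + 12s - 64s^3 + 192/n \leq 66 + 192/n$, because $12s - 64s^3$ is maximized over $s \geq 0$ at $s = 1/4$. Thus, $\Bx(\vp) \leq 66 + 192/n$, and the theorem follows from Theorem~\ref{thm:reduction}. \qed

\section{A New Bound for Transversal Matroids} \label{sec:bounds}

Fix $q \geq 2$, $K \geq 1$ and a non-empty set $A \subsetneq \bZ_q$, and let $p = |A|/q$. Two points of $\bZ_q^K$ are \emph{close} if they differ in at most one coordinate.

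\begin{definition}
Let $D = \{\omega \in \bZ_q^K \mid \sum_c \omega_c \in A\}$. The \emph{one-step matroid} $\cM_A$ is the transversal matroid over $\bZ_q^K$ in which a set $S$ is independent if there is an injection $\sigma\colon S \to D$ such that $\sigma(\omega)$ is close to $\omega$ for every $\omega \in S$.
\end{definition}

\begin{observation} \label{obs:matroid}
The following statements hold.
\begin{enumerate}
  \item Permuting the coordinates preserves independence in $\cM_A$.
  \item For every $c \in [K]$ and $b \in \bZ_q$, the set $\{\omega \mid \omega_c \in A + b\}$ is a base of $\cM_A$.
  \item $T_\rho(\one_D - p) = \rho^K (\one_D - p)$.
\end{enumerate}
\end{observation}
\begin{proof}
Permuting the coordinates preserves both $D$ and closeness. For the second part, replacing $\omega_c$ with $\omega_c - b - \sum_{c' \neq c} \omega_{c'}$ maps the given set bijectively onto $D$. For the third part, every line parallel to an axis contains exactly $|A|$ points of $D$. Hence, $\bE_c(\one_D - p) = 0$ for all $c$, which means that $\one_D - p$ has only a degree $K$ part.
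\end{proof}

We view a point of $P(\cM_A)$ as a function $Y\colon \bZ_q^K \to [0, 1]$. For a function $h$, let $\Delta h(\omega)$ be the maximum of $|h(\omega') - h(\omega)|$ over the points $\omega'$ close to $\omega$.

\begin{lemma} \label{lem:transport}
For every $Y \in P(\cM_A)$ and non-negative function $h$, $\bE[Yh] \leq \bE[\one_D h] + \bE[\Delta h]$.
\end{lemma}
\begin{proof}
By linearity, we may assume that $Y = \one_S$ for an independent set $S$ with injection $\sigma$. Then
\[
  \sum_{\omega \in S} h(\omega)
  \leq \sum_{\omega \in S} [h(\sigma(\omega)) + \Delta h(\sigma(\omega))]
  \leq \sum_{\omega \in D} h(\omega) + \sum_{\omega \in \bZ_q^K} \Delta h(\omega) \enspace,
\]
where the second inequality holds since $\sigma$ is injective and both $h$ and $\Delta h$ are non-negative.
\end{proof}

The next theorem is our new bound. It says that on a region defined by a smooth function with small influences, an independent set cannot have density noticeably above $p$. It is important that the constants do not depend on $K$.

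\begin{theorem} \label{thm:bound}
For every $q$ and $\rho \in (0, 1)$ there are $C, \gamma > 0$ for which the following holds. Let $Z\colon \bZ_q^K \to [0, 1]$ be such that all the influences of $g = T_\rho Z$ are at most $\tau$, and let $\varphi\colon [0, 1] \to [0, 1]$ be $\Lambda$-Lipschitz. Then, for every $Y \in P(\cM_A)$,
\[
  \bE[\varphi(g) \cdot (T_\rho Y - p)] \leq \rho^K + C\Lambda\tau^\gamma \enspace.
\]
\end{theorem}
\begin{proof}
Let $h = T_\rho(\varphi(g))$, which is non-negative. Since $T_\rho$ is self-adjoint and preserves constants, the left hand side equals $\bE[(Y - p)h]$. By Lemma~\ref{lem:transport}, it is at most $\bE[(\one_D - p)h] + \bE[\Delta h]$. By Observation~\ref{obs:matroid},
\[
  \bE[(\one_D - p)h] = \rho^K \cdot \bE[(\one_D - p)\varphi(g)] \leq \rho^K \enspace.
\]

It remains to bound $\bE[\Delta h]$. For $c \in [K]$ and $b \in \bZ_q$, let $\partial_{c, b}\, h(\omega) = h(\omega + b \cdot \mathbf{e}_c) - h(\omega)$, where $\mathbf{e}_c$ is the $c$-th unit vector. Take $r > 2$ from Theorem~\ref{thm:hypercontractivity}. Since $T_\rho$ commutes with $\partial_{c, b}$,
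\[
  \|\partial_{c, b}\, h\|_r
  \leq \|\partial_{c, b}\, \varphi(g)\|_2
  \leq \Lambda \cdot \|\partial_{c, b}\, g\|_2
  = \Lambda \cdot \|\partial_{c, b}\, (g - \bE_c\, g)\|_2
  \leq 2\Lambda\sqrt{\Inf_c(g)} \enspace.
\]
We now bound the maximum in the definition of $\Delta h$ by a sum of $r$-th powers, and use~\eqref{eq:noise}. This gives
\[
  (\bE[\Delta h])^r
  \leq \bE[(\Delta h)^r]
  \leq \sum_{c, b} \|\partial_{c, b}\, h\|_r^r
  \leq q(2\Lambda)^r \tau^{r/2 - 1} \sum_c \Inf_c(g)
  \leq \frac{q(2\Lambda)^r \tau^{r/2 - 1}}{1 - \rho} \enspace.
\]
Thus, the theorem holds with $\gamma = 1/2 - 1/r$ and $C = 2(q/(1 - \rho))^{1/r}$.
\end{proof}

\begin{corollary} \label{cor:box}
If $Y \in P(\cM_A)$ and all the influences of $g = T_\rho Y$ are at most $\tau$, then
\[
  \|g - \min\{g, p\}\|_2^2 \leq \rho^K + C\tau^\gamma \enspace.
\]
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:bound} with $Z = Y$ and $\varphi(x) = \max\{x - p, 0\}$.
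\end{proof}

\section{The Reduction} \label{sec:reduction}

In this section, we prove Theorem~\ref{thm:reduction}. By scaling, we may assume that the weights of the fixed objective sum to $1$ and that its functions $f_e$ take values in $[0, 1]$. In particular, each $F_e$ is $1$-Lipschitz in every coordinate.

We may also assume that the local solution is rational and that $0 < p_i < 1$ for all $i \in V$. Indeed, the local solutions form a convex set defined by rational linear equations, non-negativity constraints and a semidefinite constraint. The uniform distribution obeys all the inequalities strictly, so the strictly feasible rational solutions are dense in this set. Both $\val$ and $\Bx(\vp)$ are continuous on it.

Let $q$ be a common denominator of the numbers $p_i$, and choose sets $A_i \subseteq \bZ_q$ with $|A_i| = p_i q$. For every term $e$, we lift $\mu_e$ to a distribution $\nu_e$ over $\bZ_q^e$ as follows. Draw $x \sim \mu_e$. Then, independently for each $i \in e$, draw a uniform symbol from $A_i$ if $x_i = 1$, and from $\bZ_q \setminus A_i$ otherwise. The marginals of $\nu_e$ are uniform.

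\subsection{The Construction} \label{ssc:construction}

We prove the theorem with error $(2k + 2)\eps$ for a small rational $\eps$, which suffices. Choose constants in the following order.
\begin{itemize}
  \item Let $\rho = 1 - \eps$, and let $d$ be such that $\rho^d \leq \eps$.
  \item For every term $e$, let $\Psi_e\colon \bR^e \to \bR$ be the Lipschitz function that replaces each coordinate $i$ with the nearest point of $[0, p_i]$ and then applies $F_e$. Choose $\tau > 0$ such that $C\tau^\gamma \leq \eps^2/2$ in Theorem~\ref{thm:bound}, and such that Theorem~\ref{thm:invariance} holds for $(\nu_e, \Psi_e, d, \eps)$ for every $e$.
  \item Choose $\eta \in (0, \eps]$ such that $\rho^{1/\eta} \leq \eps^2/2$ and $\eta < \eps^2\tau^2/(4|V|)$.
\end{itemize}

Consider a Unique Games instance for this value of $\eta$. Below, a \emph{random} $v \in W$ is the endpoint of a uniformly random edge. For $\omega \in \bZ_q^K$ and a permutation $\pi$, define $\pi\omega$ by $(\pi\omega)_{\pi(c)} = \omega_c$.

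The ground set of our instance is $U \times V \times \bZ_q^K$, and the class of $i \in V$ is $U \times \{i\} \times \bZ_q^K$. For a set $S$, let $S_{u, i} = \{\omega \mid (u, i, \omega) \in S\}$. We declare $S$ to be independent if every $S_{u, i}$ is independent in $\cM_{A_i}$. This is a direct sum of transversal matroids, and is thus transversal. The objective $f(S)$ is the expected outcome of the following experiment.
\begin{enumerate}
  \item Pick a random $v \in W$, and pick a term $e$ with probability $w_e$.
  \item Draw strings $\omega^i \in \bZ_q^K$ for $i \in e$ by sampling $(\omega^i_c)_{i \in e}$ from $\nu_e$, independently for each $c \in [K]$.
  \item Independently for each $i \in e$, pick a uniform neighbor $u_i$ of $v$, and obtain $\tilde\omega^i$ from $\omega^i$ by resampling every coordinate with probability $1 - \rho$.
  \item Apply $f_e$ to the bits indicating whether the elements $(u_i, i, \pi_{u_i v}\tilde\omega^i)$ belong to $S$.
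\end{enumerate}
The elements in the last step lie in different classes, so they are distinct. Hence, $f$ is a $\Gamma$-objective of the form promised by the theorem. It can be written down in polynomial time, since $q$, $K$ and $|V|$ are constants.

\subsection{The Analysis}

\begin{lemma} \label{lem:yes}
Let $\ell$ be a labeling satisfying a $1 - \eta$ fraction of the edges. Then the set $S = \{(u, i, \omega) \mid \omega_{\ell(u)} \in A_i\}$ is independent, and $f(S) \geq \val - 2k\eps$.
\end{lemma}
\begin{proof}
Independence follows from Observation~\ref{obs:matroid}. Condition on $e$. With probability at least $1 - k(\eta + \eps) \geq 1 - 2k\eps$, all the edges $u_i v$ are satisfied and coordinate $\ell(v)$ is not resampled in any string. This event is independent of the strings $\omega^i$. When it occurs, the $i$-th input of $f_e$ indicates whether $\omega^i_{\ell(v)} \in A_i$, so the input is distributed according to $\mu_e$. The lemma follows since $f_e \geq 0$ and $\val \leq 1$.
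\end{proof}

From now on, we consider a no instance, and thus $\rho^K \leq \eps^2/2$. Given a set $S$, define for every $v \in W$ and $i \in V$
\[
  Z_{v, i}(\omega) = \Pr_u[\pi_{uv}\omega \in S_{u, i}]
  \qquad\text{and}\qquad
  g_{v, i} = T_\rho Z_{v, i} \enspace,
\]
where $u$ is a uniform neighbor of $v$. Given $v$, $e$ and the strings $\omega^i$, the inputs of $f_e$ are independent bits with means $g_{v, i}(\omega^i)$. Therefore,
\begin{equation} \label{eq:value}
  f(S) = \bE_v[\Phi(v)] \enspace,
  \qquad\text{where}\qquad
  \Phi(v) = \sum_e w_e \cdot \bE\big[F_e\big((g_{v, i}(\omega^i))_{i \in e}\big)\big] \enspace.
\end{equation}
We call $v$ \emph{good} if $\Inf_c(g_{v, i}) \leq \tau$ for all $i \in V$ and $c \in [K]$. The next lemma is the standard decoding argument of~\cite{KKMO07}. It does not require $S$ to be independent.

\begin{lemma} \label{lem:decode}
For every set $S$, a random $v$ is good with probability at least $1 - \eps$.
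\end{lemma}
\begin{proof}
For $u \in U$, let $L(u)$ be the set of coordinates with influence at least $\tau/2$ on $T_\rho \one_{S_{u, i}}$ for some $i \in V$. By~\eqref{eq:noise}, $|L(u)| \leq 2|V|/(\eps\tau)$. Label $u$ with a uniform member of $L(u)$, or arbitrarily if $L(u)$ is empty.

If $v$ is not good, then label it with a coordinate $c$ such that $\Inf_c(g_{v, i}) > \tau$ for some $i$. By the convexity of influences, $\bE_u[\Inf_{\pi_{uv}(c)}(T_\rho \one_{S_{u, i}})] > \tau$. Influences are at most $1$, so at least a $\tau/2$ fraction of the neighbors $u$ of $v$ have $\pi_{uv}(c) \in L(u)$. Hence, if the lemma were false, then the expected fraction of satisfied edges would be at least $\eps \cdot (\tau/2) \cdot \eps\tau/(2|V|) > \eta$, which is a contradiction.
\end{proof}

\begin{lemma} \label{lem:good}
If $S$ is independent and $v$ is good, then $\Phi(v) \leq \Bx(\vp) + (2k + 1)\eps$.
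\end{lemma}
\begin{proof}
Write $g_i$ for $g_{v, i}$. By the first part of Observation~\ref{obs:matroid}, $Z_{v, i}$ is an average of independent sets of $\cM_{A_i}$. Thus, Corollary~\ref{cor:box} gives $\|g_i - \min\{g_i, p_i\}\|_2 \leq \eps$. Each string $\omega^i$ is uniform, so replacing $F_e$ with $\Psi_e$ in~\eqref{eq:value} changes $\Phi(v)$ by at most $k\eps$. By~\eqref{eq:noise}, replacing every $g_i$ with $g_i^{\leq d}$ then changes it by at most another $k\eps$. We get
\begin{equation} \label{eq:truncated}
  \Phi(v) \leq \sum_e w_e \cdot \bE\big[\Psi_e\big((g_i^{\leq d}(\omega^i))_{i \in e}\big)\big] + 2k\eps \enspace.
\end{equation}

Different terms use different distributions $\nu_e$. Our next goal is to replace all of them with a single Gaussian distribution. For each $i \in V$, choose an orthonormal basis $\xi_{i, 1}, \dotsc, \xi_{i, q - 1}$ of the mean zero functions on $\bZ_q$ with $\xi_{i, 1} = (\one_{A_i} - p_i)/\sqrt{p_i(1 - p_i)}$. For $l \geq 2$, the function $\xi_{i, l}$ has mean zero both on $A_i$ and on its complement. Under $\nu_e$, the symbols are independent given $x$. Hence, for distinct $i, j \in e$, the covariance of $\xi_{i, l}$ and $\xi_{j, l'}$ is zero unless $l = l' = 1$, in which case it is
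\[
  R_{ij} = \frac{X_{ij} - p_i p_j}{\sqrt{p_i(1 - p_i)\, p_j(1 - p_j)}} \enspace.
\]
This formula defines a positive semidefinite matrix $R$ over all of $V$, with unit diagonal. Consider a centered Gaussian vector indexed by $V \times [q - 1]$ whose entries $(i, 1)$ have covariance $R$, and whose remaining entries are independent standard Gaussians. Its covariance matches that of $\nu_e$ for every $e$ simultaneously. Let $\zeta_1, \dotsc, \zeta_K$ be independent copies of this vector.

By Theorem~\ref{thm:invariance}, replacing each $g_i^{\leq d}(\omega^i)$ in~\eqref{eq:truncated} with $g_i^{\leq d}[\zeta]$ changes the right hand side by at most $\eps$. Let $y_i$ be the point of $[0, p_i]$ nearest to $g_i^{\leq d}[\zeta]$. The random vector $\vy$ does not depend on $e$, and always obeys $\mathbf{0} \leq \vy \leq \vp$. Therefore,
\[
  \Phi(v) \leq \bE\Big[\sum_e w_e F_e(\vy|_e)\Big] + (2k + 1)\eps \leq \Bx(\vp) + (2k + 1)\eps \enspace. \qedhere
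\]
\end{proof}

Since $\Phi(v) \leq 1$ for every $v$, Lemmata~\ref{lem:decode} and~\ref{lem:good} show that every independent set of a no instance has value at most $\Bx(\vp) + (2k + 2)\eps$. Together with Lemma~\ref{lem:yes}, this completes the proof of Theorem~\ref{thm:reduction}.

We note that when the fixed objective has a single term, $\Psi_e \leq \Bx(\vp)$ holds pointwise. Thus, Theorems~\ref{thm:monotone} and~\ref{thm:cut} do not need the invariance principle.

\section{Concluding Remarks}

We have determined, under the UGC, how well the optimum of an explicit submodular objective with bounded terms can be approximated subject to a matroid constraint. For monotone terms and for graph cuts, rounding a linear program cannot be improved upon. Several questions remain. The first is whether $\inf_\Gamma \alpha(\Gamma)$, which is at most $66/133$ by Section~\ref{sec:ratios}, equals the threshold of the value oracle model. The analogous question without constraints is whether the factor $2/3$ of Theorem~\ref{thm:unconstrained} can be lowered to $1/2$. It would also be interesting to find a solution, and not only a value, achieving $\alpha(\Gamma) - \eps$ for every $\Gamma$. Finally, Theorems~\ref{thm:cut} and~\ref{thm:partition} separate transversal matroids from partition matroids, and we do not know on which side graphic matroids fall.

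\appendix

\section{Unconstrained Maximization} \label{app:unconstrained}

In this section, we prove Theorem~\ref{thm:unconstrained}. Apply the construction of Section~\ref{ssc:construction} to the single edge from the proof of Theorem~\ref{thm:cut}, with $V = \{1, 2\}$, $q = 2$ and $A_1 = A_2 = \{0\}$. Let $f$ be the resulting cut function. We drop the constraint, and use the rank function $\mathrm{rk}$ of $\cM_{\{0\}}$ in the objective instead. For $B \subseteq \bZ_2^K$, let
\[
  \lambda(B) = 2^{-K} \cdot [\mathrm{rk}(B) + \mathrm{rk}(\bZ_2^K \setminus B)] - \tfrac{1}{2} \enspace.
\]
The matroid has rank $2^{K - 1}$, so $\lambda$ is a scaling of its connectivity function. It is symmetric and submodular, takes values in $[0, 1/2]$, and depends on a constant number of bits. The new objective is
\[
  f'(S) = \tfrac{1}{2} f(S) + \tfrac{1}{2} \bE_{v, u, i}[\lambda(S_{u, i})] \enspace,
\]
where $v$ is random, $u$ is a uniform neighbor of $v$, and $i$ is uniform in $V$.

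In a yes instance, take the set $S$ from Lemma~\ref{lem:yes}. By Observation~\ref{obs:matroid}, every $S_{u, i}$ and its complement are bases, so $\lambda(S_{u, i}) = 1/2$. Hence, $f'(S) \geq 3/4 - 2\eps$.

Consider now a no instance, an arbitrary set $S$ and a good vertex $v$. Fix $i$, and let $g = g_{v, i}$. Choose a maximum independent subset of $S_{u, i}$ for each neighbor $u$, and average these subsets as in the definition of $Z_{v, i}$. This yields $Y \in P(\cM_{\{0\}})$ with $Y \leq Z_{v, i}$ and $\bE[Y] = 2^{-K} \bE_u[\mathrm{rk}(S_{u, i})]$. Let $\varphi$ be $0$ on $[0, 1/2]$, $1$ on $[1/2 + \eps, 1]$ and linear in between. Theorem~\ref{thm:bound} with $\Lambda = 1/\eps$, together with $T_\rho Y \leq g$, gives
\begin{align*}
  \bE[Y]
  &= \bE[\varphi(g) \cdot T_\rho Y] + \bE[(1 - \varphi(g)) \cdot T_\rho Y] \\
  &\leq \bE[\varphi(g)/2 + (1 - \varphi(g)) \cdot g] + \eps
  \leq \bE[\min\{g, 1/2\}] + 2\eps \enspace.
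\end{align*}
The same argument applies to the complement of $S$, since $1 - g$ has the same influences as $g$. Adding the two bounds, we get $\bE_u[\lambda(S_{u, i})] \leq 1/2 - \bE[|g - 1/2|] + 4\eps$.

Let $x_i = g_{v, i}(\omega^i) - 1/2$. By~\eqref{eq:value}, $\Phi(v) = \bE[1/2 - 2x_1x_2]$. Hence, the contribution of $v$ to $f'(S)$ is at most
\[
  \bE\left[\frac{1}{2} - x_1x_2 - \frac{|x_1| + |x_2|}{4}\right] + 2\eps \leq \frac{1}{2} + 2\eps \enspace,
\]
where the inequality holds since $|x_1|, |x_2| \leq 1/2$. By Lemma~\ref{lem:decode}, $f'(S) \leq 1/2 + 3\eps$. The theorem follows since $\eps$ is arbitrary. \qed

\section{Max-Cut Subject to a Partition Matroid} \label{app:partition}

In this section, we prove Theorem~\ref{thm:partition}. Let the parts be $V_j$, with capacities $k_j$. Solve the program from the proof of Theorem~\ref{thm:main} with the following additional constraints, which every independent set obeys: $X$ is entrywise non-negative, and $\sum_{l \in V_j} X_{il} \leq k_j p_i$ for all $i \in V_j$. We ignore the numerical errors, which can be absorbed into the constant $c$.

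For an edge $e = \{i, l\}$, let $s_e = p_i + p_l - 2X_{il}$ be its value in the program, and let $m_e = p_i + p_l - 2p_ip_l$ be its value at $\vp$. Note that $s_e \leq \min\{p_i + p_l, 2 - p_i - p_l\}$. For a real number $x$, let $[x]$ be the nearest point of $[-L, L]$. Here, $L \geq 1$ is a constant such that $\|g - [g]\|_2 \leq 1/50$ for every centered Gaussian $g$ of variance at most $1/4$. Let $\theta = 1/(2500L)$ and $\delta = \theta/50$. An edge is \emph{tight} if $s_e \geq 1 - \delta$ and the marginals of both its endpoints are within $\delta$ of $1/2$.

\begin{lemma} \label{lem:loose}
Every edge obeys $m_e \geq s_e/2$. An edge that is not tight obeys $m_e \geq (1/2 + \delta^2/4) \cdot s_e$.
\end{lemma}
\begin{proof}
By symmetry, we may assume that $a = p_i + p_l \leq 1$. Let $b = p_i - p_l$. Then
\[
  2m_e - s_e = a(1 - a) + b^2 + (a - s_e) \enspace,
\]
and the three summands are non-negative. If the edge is not tight, then $1 - a \geq \delta/2$, or $|b| \geq \delta$, or $a - s_e \geq \delta/2$. In each case, one of the summands is at least $\delta^2 s_e/2$.
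\end{proof}

\begin{lemma} \label{lem:tight}
One can sample $\vy \in P(\cM)$ such that the expected value of every tight edge at $\vy$ is at least $1/2 + \theta^2/6$.
\end{lemma}
\begin{proof}
Let $(g_i)$ be a centered Gaussian vector with covariance $X - \vp\vp^\top$. Let $C_j$ be the set of elements $i \in V_j$ with $|p_i - 1/2| \leq \delta$, and let $r_j = k_j - \sum_{i \in C_j} p_i \geq 0$. For $i \in C_j$, set
\[
  y_i = p_i + \theta[g_i] - t_j \enspace,
  \qquad\text{where}\qquad
  t_j = \frac{1}{|C_j|} \cdot \max\Big\{0,\; \theta\sum_{l \in C_j} [g_l] - r_j\Big\} \enspace.
\]
Set all other coordinates to $0$. Then $\vy \in [0, 1]^\cN$ and $\sum_{i \in V_j} y_i \leq k_j$, so $\vy \in P(\cM)$.

If $r_j \geq \theta L|C_j|$, then $t_j = 0$. Otherwise, the additional constraints give
\[
  \mathrm{Var}\Big(\sum_{i \in C_j} g_i\Big)
  \leq k_j \sum_{i \in C_j} p_i - \Big(\sum_{i \in C_j} p_i\Big)^2
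  \leq r_j|C_j|
  \leq \frac{|C_j|^2}{2500} \enspace,
\]
and thus $\|t_j\|_2 \leq 2\theta/50$. In both cases, $y_i - 1/2 = \theta g_i + h_i$ for a random variable $h_i$ with $\|h_i\|_2 \leq \delta + \theta/50 + 2\theta/50 \leq \theta/10$.

A tight edge $\{i, l\}$ has $\bE[g_i g_l] = (m_e - s_e)/2 \leq -1/5$. Since $\|g_i\|_2, \|g_l\|_2 \leq 1/2$, its expected value is
\[
  \frac{1}{2} - 2 \cdot \bE\Big[\Big(y_i - \frac{1}{2}\Big)\Big(y_l - \frac{1}{2}\Big)\Big]
  \geq \frac{1}{2} + 2\theta^2\Big(\frac{1}{5} - \frac{1}{10} - \frac{1}{100}\Big)
  \geq \frac{1}{2} + \frac{\theta^2}{6} \enspace. \qedhere
\]
\end{proof}

The algorithm rounds both $\vp$ and $\vy$ by Theorem~\ref{thm:pipage}, and returns the better set. Let $\beta$ be the fraction of $\val$ contributed by edges that are not tight. Since $s_e \leq 1$ and every edge has a non-negative value at $\vy$, the two lemmata show that the expected value of the output is at least
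\[
  \max\left\{\frac{1}{2} + \frac{\beta\delta^2}{4},\; (1 - \beta)\left(\frac{1}{2} + \frac{\theta^2}{6}\right)\right\} \cdot \val \enspace.
\]
This is at least $(1/2 + c) \cdot \OPT$ for a constant $c > 0$ that does not depend on $\beta$. \qed

\end{document}
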